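# The stochastic maximum principle in Bellman form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider stochastic control problems with controlled volatility and an arbitrary control set. We prove that an optimal control minimizes the Hamiltonian of the Bellman equation, $\ell+p\cdot b+\frac12\operatorname{tr}(\Gamma\sigma\sigma^\top)$, where $\Gamma$ is an explicit function of the usual adjoint processes. No regularity of the value function is assumed. This implies Peng's maximum principle and is strictly stronger, already for scalar linear-quadratic problems. For nondegenerate noise, neither the second adjoint process nor second derivatives of the data are needed. The results hold for fully path-dependent systems with control delays given by arbitrary finite measures. They cover fractional Volterra equations with every positive Hurst index and, for nondegenerate noise, dependence on running maxima.

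## 1. Introduction

Consider first the classical problem of minimizing $\mathbb E[h(X_T)+\int_0^T\ell(t,X_t,u_t)\,dt]$ subject to $dX=b(t,X,u)\,dt+\sigma(t,X,u)\,dW$, with $u_t$ in a set $U$ that need not be convex. Let $\bar u$ be optimal, with diffusion coefficient $\bar\sigma$, first adjoint process $(p,q)$ and second adjoint process $P$. Put $\langle A,B\rangle=\operatorname{tr}(A^\top B)$ and $H=\ell+p\cdot b+\langle q,\sigma\rangle$. Peng's maximum principle [14] states that
$$
\delta H+\tfrac12\langle P\delta\sigma,\delta\sigma\rangle\ge0, \tag{1}
$$
where $\delta$ is the change caused by replacing $\bar u_t$ with any $v\in U$.

If the value function $V$ is smooth, dynamic programming gives more. With $\Gamma_t=D^2V(t,\bar X_t)$, the control $\bar u_t$ minimizes
$$
G=\ell+p\cdot b+\tfrac12\langle\Gamma,\sigma\sigma^\top\rangle . \tag{2}
$$
In that case $q=\Gamma\bar\sigma$ and $\Gamma\preceq P$, and the left side of (1) equals $\delta G+\frac12\langle(P-\Gamma)\delta\sigma,\delta\sigma\rangle$. So (1) has slack. Without smoothness, the known substitutes are that $(p,P)$ is a superjet of $V$ and that $\operatorname{tr}\bar\sigma^\top(P\bar\sigma-q)\ge0$; see [18, Ch. 5] and [15].

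### Previous results for systems with memory

- **Delay equations.** Guatteri and Masiero [5] treat state and control delays given by general measures, for convex $U$. They note that dependence on the supremum of the path is not covered. For nonconvex $U$, analogues of (1) are due to Meng, Shi, Wang and Zhang [13] (pointwise and exponentially distributed state delay, pointwise control delay) and to Guatteri and Masiero [6] (state delay through general measures).
- **General path dependence.** Hu and Peng [8] and Liu, Song and Wang [10] treat convex $U$.
- **Volterra equations.** Wang and Yong [16] prove an analogue of (1) for regular kernels. Hamaguchi [7] allows singular diffusion kernels in $L^6$. For the kernel $t^{\alpha-1/2}$ this requires Hurst index $\alpha>1/3$.

### What is new

1. **Theorem 1.** Every optimal control minimizes (2), with
$$
\Gamma=P-K(\bar\sigma^\top K)^+K^\top,\qquad K=P\bar\sigma-q .
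$$
Here $^+$ is the Moore–Penrose inverse. The matrix $\bar\sigma^\top K$ is symmetric and positive semidefinite. The noise may be degenerate.
2. **Theorem 2.** For nondegenerate noise, $\Gamma$ is determined by $q=\Gamma\bar\sigma$. The principle then holds for Lipschitz data that are differentiable only once, and only along the optimal path.
3. **Theorem 3.** In the nondegenerate Markov case, if $p$ is a smooth function of time and state, the principle is also sufficient, without convexity. This fails for (1).

Theorems 1 and 2 are proved for general path-dependent data and general control delays. To my knowledge they are new even for Markov problems. For general path dependence, and for Hurst indices $\alpha\le1/3$, even (1) appears to be new.

The state is finite dimensional, and the data are deterministic functionals of the state and control paths. Some of the cited papers allow random coefficients, but Section 7 shows that the sharpened principle is false for those.

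### Method

We replace the spike variation by a relaxed variation, which mixes $\bar u$ with a competitor in proportion $\rho$. The mixed system is driven by a Brownian motion of twice the dimension. We may rotate this Brownian motion relative to the one that generates the controls. One rotation, of size $\sqrt\rho$, gives (1). Optimizing over rotations gives (2).

Relaxation and chattering are classical [3, 12], and a relaxed version of (1) is proved in [1]. For deterministic delay systems, relaxation and integral forms of the Weierstrass condition appear in [17, 2]. Rotations of the noise occur in Krylov's quasiderivatives [9]. Defining adjoint processes by duality follows [4, 11].

## 2. Setting and results

### Spaces

Let $W,W'$ be independent $m$-dimensional Brownian motions on $[0,\infty)$, realized on a product of Wiener spaces. Let $\mathbb F$ and $\mathbb G$ be the augmented filtrations of $W$ and of $(W,W')$. The control problem involves only $W$. "A.e." refers to $dt\otimes\mathbb P$ on $[0,T]\times\Omega$.

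Fix $\kappa\in[0,\frac12)$. Let $\mathcal X$ be the closure of $C^1([0,T];\mathbb R^n)$ for the norm
$$
\|x\|=\|x\|_\kappa=|x_0|+\sup_{s<t}\frac{|x_t-x_s|}{(t-s)^\kappa}.
$$
This space is separable and contains all paths that are Hölder of order greater than $\kappa$. For $\kappa=0$ it is $C([0,T];\mathbb R^n)$. We need $\kappa>0$ only for Volterra equations. Write $x^t=x_{\cdot\wedge t}$.

We use three classes of processes, relative to $\mathbb F$ unless another filtration is indicated:

- $\mathbb L$: progressive processes in $L^r(dt\otimes\mathbb P)$ for every $r<\infty$;
- $\mathbb L^*$: progressive processes in $L^r(dt\otimes\mathbb P)$ for some $r>1$;
- $\mathbb S$: adapted processes with paths in $\mathcal X$ and $\mathbb E\|X\|^r<\infty$ for every $r<\infty$.

Boundedness, convergence, $O(\cdot)$ and $o(\cdot)$ in $\mathbb L$ or $\mathbb S$ are meant for every $r$. A bounded family that converges in measure converges in this sense.

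The Burkholder–Davis–Gundy inequality and Kolmogorov's criterion give, for $\kappa'<\frac12$ and $r>4/(1-2\kappa')$,
$$
\mathbb E\Big\|\int_0^{\cdot\wedge t}\beta\,ds+\int_0^{\cdot\wedge t}\gamma\,dW\Big\|_{\kappa'}^r\le C\,\mathbb E\int_0^t(|\beta|^r+|\gamma|^r)\,ds. \tag{3}
$$
Picard iteration and Gronwall's lemma then give the following, for any Brownian motion.

**Stability.** An Itô equation whose progressive, nonanticipative coefficients are $L$-Lipschitz on $\mathcal X$ and belong to $\mathbb L$ at $x=0$ has a unique solution $X\in\mathbb S$. If $\tilde X\in\mathbb S$ satisfies the integral equation up to an additive error $e$, then $\mathbb E\|X-\tilde X\|^r\le C\,\mathbb E\|e\|^r$ for all large $r$. The constant depends only on $r,L,T,\kappa$ and the dimensions.

### The control problem

Let $U\subset\mathbb R^k$ be a nonempty Borel set, and let $\mathcal U$ be the set of $U$-valued processes in $\mathbb L$. Let $\mu,\nu$ be finite matrix-valued measures on $[0,T]$, with $\mu$ purely atomic and $\nu$ atomless. Put
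$$
a^u_t=(\mu*u)_t=\int_{[0,t]}\mu(ds)\,u_{t-s},\qquad c^u=\nu*u .
$$
By Young's inequality both convolutions are bounded on every $L^r$. The problem is to minimize over $\mathcal U$
$$
J(u)=\mathbb E\Big[h(X)+\int_0^T\ell(t,X,c^u_t,a^u_t)\,dt\Big],
$$
where $X_0\in\mathbb R^n$ is fixed and
$$
dX_t=b(t,X,c^u_t,a^u_t)\,dt+\sigma(t,X,c^u_t,a^u_t)\,dW_t .
$$
*No control delay* means $\mu=\delta_0I$ and $\nu=0$.

Write $y=(x,c)$, and let $f$ stand for any of $b,\sigma,\ell,h$. We always assume:

**(C0)** The data are Borel and continuous in $a$. The values of $b,\sigma,\ell$ at time $t$ depend on $x$ only through $x^t$. The functions $b,\sigma$ are Lipschitz in $x$, uniformly in the other variables. For some $C$,
$$
|f(t,0,a)|\le C(1+|a|)^C,\qquad |f(t,y,a)-f(t,y',a)|\le C(1+\|y\|+\|y'\|+|a|)^C\|y-y'\| .
$$

Fix $\bar u\in\mathcal U$, with associated processes $\bar X,\bar c,\bar a$. We use one of two further conditions.

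**(C1)** A.e., $f(t,\cdot,\bar a_t)$ is Gâteaux differentiable at $(\bar X,\bar c_t)$.

**(C2)** Each $f(t,\cdot,a)$ is twice continuously Fréchet differentiable, with $\|D^2_yf\|\le C(1+\|y\|+|a|)^C$.

The derivatives $f_x,f_c,f_{xx}$ are always evaluated at $(t,\bar X,\bar c_t,\bar a_t)$. Applied to measurable directions they are measurable, being limits of difference quotients. Put $f_t(a)=f(t,\bar X,\bar c_t,a)$ and $\bar f_t=f_t(\bar a_t)$. For a competitor $u\in\mathcal U$ put
$$
\delta f_t=f_t(a^u_t)-\bar f_t,\qquad \delta c=c^u-\bar c .
$$

### Adjoint processes

For $\mathbb G$-progressive $\beta,g,\gamma\in\mathbb L$, consider
$$
dY=(b_xY+\beta)\,dt+(\sigma_xY+g)\,dW+\gamma\,dW',\qquad Y_0=0. \tag{4}
$$
Write $Z^\gamma$ for the solution when $\beta=0$ and $g=0$.

**Lemma 1.** (a) Under (C1) there is a unique $\mathbb F$-progressive pair $(p,q)\in\mathbb L^*$ such that every solution of (4) satisfies
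$$
\mathbb E\Big[h_xY+\int_0^T\ell_xY\,dt\Big]=\mathbb E\int_0^T\big(p\cdot\beta+\langle q,g\rangle\big)\,dt. \tag{5}
$$
(b) Put $H=\ell+p\cdot b+\langle q,\sigma\rangle$. Under (C2) there is a unique symmetric $n\times n$ process $P\in\mathbb L^*$ such that, for all $\mathbb F$-progressive $\gamma\in\mathbb L$,
$$
\mathbb E\Big[h_{xx}(Z^\gamma,Z^\gamma)+\int_0^TH_{xx}(Z^\gamma,Z^\gamma)\,dt\Big]=\mathbb E\int_0^T\langle P\gamma,\gamma\rangle\,dt. \tag{6}
$$

Section 3 proves this and shows that these are the usual adjoint processes in the classical case.

### Main results

Given a symmetric process $\Gamma$, set
$$
G_t(a)=\ell_t(a)+p_t\cdot b_t(a)+\tfrac12\langle\Gamma_t,\sigma_t(a)\sigma_t(a)^\top\rangle .
$$
The *Bellman inequality* for $u\in\mathcal U$ is
$$
\mathbb E\int_0^T\big[G_t(a^u_t)-G_t(\bar a_t)+H_c(t)\,\delta c_t\big]\,dt\ge0. \tag{B}
$$
Integrability of the bracket is part of the statement.

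**Theorem 1.** Assume (C2), and let $\bar u$ be optimal. Put $K=P\bar\sigma-q$ and $A=\bar\sigma^\top K$. Then a.e. $A$ is symmetric and positive semidefinite. With
$$
\Gamma=P-KA^+K^\top\preceq P,
$$
inequality (B) holds for every $u\in\mathcal U$. Moreover, a.e., $\sigma_t(a^u_t)^\top(q-\Gamma\bar\sigma)=0$ and
$$
\delta G=\delta H+\tfrac12\langle P\delta\sigma,\delta\sigma\rangle-\tfrac12\langle A^+K^\top\delta\sigma,K^\top\delta\sigma\rangle . \tag{7}
$$

The last term of (7) is the gain over Peng's inequality.

**Theorem 2.** Assume only (C1), and let $\bar u$ be optimal. Then $\bar\sigma^\top q$ is symmetric a.e. With $\Gamma=(\bar\sigma^+)^\top\bar\sigma^\top q\,\bar\sigma^+$, inequality (B) holds for every $u\in\mathcal U$ such that $\delta\sigma=\bar\sigma\Lambda$ for some $\Lambda\in\mathbb L$. In particular, if $\bar\sigma\bar\sigma^\top\succeq\varepsilon I$ for some $\varepsilon>0$, then (B) holds for every $u\in\mathcal U$.

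Wherever $\bar\sigma$ has rank $n$, both theorems give $q=\Gamma\bar\sigma$, that is, $\Gamma=q\bar\sigma^\top(\bar\sigma\bar\sigma^\top)^{-1}$.

**Corollary.** Let $\bar u$ be optimal, and suppose there is no control delay. Under (C2),
$$
G_t(\bar u_t)=\min_{v\in U}G_t(v)\quad\text{a.e.} \tag{8}
$$
Under (C1), (8) holds a.e. on the set where $\bar\sigma$ has rank $n$.

## 3. The adjoint processes

**Proof of Lemma 1.** (a) First let $\gamma=0$ and let $\beta,g$ be $\mathbb F$-progressive. By (3) and stability, the left side of (5) is a linear functional of $(\beta,g)$, bounded in the $L^r$ norm for a large $r$. The duality of $L^r$ spaces gives a unique pair $(p,q)$.

In general, integrate (4) over the variable $W'$. The $dW'$ integral disappears, and $b_x,\sigma_x,\ell_x,h_x,p,q$ depend only on $W$. This reduces (5) to the first case.

(b) Let $\mathcal Q(\gamma,\gamma')$ be the symmetric bilinear form whose diagonal is the left side of (6). By Hölder's inequality it is bounded on $L^r\times L^r$ for a large $r$.

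If $R$ is $\mathbb F$-progressive with values in the orthogonal group $\mathrm O(m)$, then $(W,\int R\,dW')$ has the law of $(W,W')$. Hence
$$
\mathcal Q(\gamma R,\gamma'R)=\mathcal Q(\gamma,\gamma').
$$
Constant sign changes show that different columns do not interact. Permutations show that all columns contribute in the same way. Thus $\mathcal Q(\gamma,\gamma')=\sum_j\mathcal Q_1(\gamma_j,\gamma_j')$, where $\gamma_j$ is the $j$th column and $\mathcal Q_1$ is a bounded symmetric form.

Take $R=(1_D-1_{D^c})I$, with $D$ a progressive set. This gives $\mathcal Q_1(1_Dz,1_{D^c}z')=0$, and therefore $\mathcal Q_1(1_Dz,z')=\mathcal Q_1(z,1_Dz')$. By linearity and density, $\mathcal Q_1(\phi z,z')=\mathcal Q_1(z,\phi z')$ for all scalar $\phi\in\mathbb L$.

Let $P^{ij}$ represent the bounded functional $\phi\mapsto\mathcal Q_1(\phi e_i,e_j)$. Then $\mathcal Q_1(\phi e_i,\psi e_j)=\mathbb E\int\phi\psi P^{ij}dt$. This proves (6), symmetry and uniqueness. ∎

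**The backward equation for $(p,q)$.** Let $\kappa=0$. Then $\mathfrak m=h_x+\int_0^TH_x\,dt$ is a random vector measure on $[0,T]$. Let $\mathfrak m^o$ be its dual optional projection. For $\mathbb F$-progressive $\beta,g$ and $Y=\int\beta\,dt+\int g\,dW$, identity (5) gives
$$
\mathbb E\int Y\cdot d\mathfrak m^o=\mathbb E\int_0^T(p\cdot\beta+\langle q,g\rangle)\,dt .
$$
Taking $g=0$ gives $p_t=\mathbb E[\mathfrak m^o((t,T])\mid\mathcal F_t]$. Taking $\beta=0$ shows that $q$ is the integrand in the martingale representation of $\mathfrak m^o([0,T])$. Thus, a.e.,
$$
p_t=\mathfrak m^o((t,T])-\int_t^Tq\,dW .
$$
For delay equations this is an anticipated backward equation of the kind studied in [5]. For Markov data it is the usual equation
$$
-dp=H_x\,dt-q\,dW,\qquad p_T=Dh(\bar X_T). \tag{9}
$$

**The backward equation for $P$.** For Markov data under Peng's assumptions, his second adjoint equation is
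$$
-dP=\Big[b_x^\top P+Pb_x+\sum_j\big(\sigma_x^{j\top}P\sigma_x^j+\sigma_x^{j\top}Q^j+Q^j\sigma_x^j\big)+H_{xx}\Big]dt-\sum_jQ^jdW^j,
$$
with $P_T=D^2h(\bar X_T)$. By Itô's formula, $Z^\gamma\cdot PZ^\gamma$ has drift $\langle P\gamma,\gamma\rangle-H_{xx}(Z^\gamma,Z^\gamma)$. So Peng's process satisfies (6) and coincides with ours.

## 4. Relaxation with rotated noise

Fix $u\in\mathcal U$ and $\rho\in(0,1)$. Put $c^\rho=\bar c+\rho\,\delta c$, and for $f=b,\sigma,\ell$ write
$$
f^0(X)=f(t,X,c^\rho_t,\bar a_t),\qquad f^1(X)=f(t,X,c^\rho_t,a^u_t).
$$
Let $R$ be $\mathbb F$-progressive with values in $\mathrm O(2m)$, and equal to $I$ after time $T$. Define a $2m$-dimensional Brownian motion by $d(B^0,B^1)=R\,d(W,W')$. The relaxed state, started at $X_0$, and its cost are
$$
dX=\big[(1-\rho)b^0(X)+\rho b^1(X)\big]dt+\sqrt{1-\rho}\,\sigma^0(X)\,dB^0+\sqrt\rho\,\sigma^1(X)\,dB^1, \tag{10}
$$
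$$
J^{\rho,R}=\mathbb E\Big[h(X)+\int_0^T\big((1-\rho)\ell^0(X)+\rho\,\ell^1(X)\big)dt\Big].
$$
The controls $u,\bar u$ remain functionals of $W$, so the cost does depend on $R$.

**Proposition 2.** $J^{\rho,R}\ge\inf_{\mathcal U}J$.

We will switch rapidly between $\bar u$ and $u$. The frequency must resonate with every atom of $\mu$ and be averaged out by $\nu$. Let $\chi$ be the $1$-periodic function equal to $1_{[0,\rho)}$ on $[0,1)$, and put $\chi_N(t)=\chi(Nt)$.

**Lemma 3.** For each $w\in\mathbb L$ there is a sequence of integers $N\to\infty$ along which, in $\mathbb L$,
$$
\mu*(\chi_Nw)-\chi_N\,(\mu*w)\to0,\qquad \nu*(\chi_Nw)\to\rho\,\nu*w .
$$

**Proof.** Both families are bounded in $\mathbb L$, so $L^2$ convergence suffices. Extend $w$ by zero outside $[0,T]$. For an integer $j\ne0$, Plancherel's theorem gives
$$
\big\|\nu*(e^{2\pi ijN\cdot}w)\big\|_{L^2}^2\le\mathbb E\int_{\mathbb R}|\hat\nu(\xi+jN)|^2|\hat w(\xi)|^2d\xi .
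$$
For fixed $\xi$, the entries of $\hat\nu(\xi+jN)$, $N\in\mathbb Z$, are Fourier coefficients of atomless measures on the circle. Wiener's lemma says that the squared moduli of such coefficients tend to zero in Cesàro mean. By dominated convergence, so does the right side.

Put $\varepsilon_N=\|\nu*((\chi_N-\rho)w)\|_{L^2}$. For any trigonometric polynomial $\psi$, uniformly in $N\ge1$,
$$
\|(\chi-\rho-\psi)(N\cdot)\,w\|_{L^2}\le C\|\chi-\rho-\psi\|_{L^4(0,1)}\|w\|_{L^4}.
$$
The right side can be made arbitrarily small with $\psi$ of mean zero. Hence $\varepsilon_N\to0$ in Cesàro mean. In particular, for each integer $M\geq 1$, the set $\{N:\varepsilon_N\ge1/M\}$ has density zero.

Let $s_1,s_2,\dots$ be the atoms of $\mu$. The set
$$
\mathcal B_M=\{N:\operatorname{dist}(Ns_i,\mathbb Z)\le1/M\text{ for all }i\le M\}
$$
has lower density at least $M^{-M}$. To see this, divide the torus into boxes of side $1/M$. Among the integers $1,\dots,N_0$, at least $N_0M^{-M}$ send $(Ns_i)_{i\le M}$ into the same box, and their differences lie in $\mathcal B_M$.

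We can therefore choose $N\ge M$ in $\mathcal B_M$ with $\varepsilon_N<1/M$. As $M\to\infty$ the second limit follows. For the first, the difference equals
$$
\sum_i\mu(\{s_i\})\,\big[\chi(Nt-Ns_i)-\chi(Nt)\big]\,w_{t-s_i}.
$$
Each term tends to zero in $L^2$, and the norms are dominated by the summable sequence $|\mu(\{s_i\})|\,\|w\|_{L^2}$. ∎

**Proof of Proposition 2.**

*Step 1: simple rotations.* The process $R$ is a limit in measure of simple processes $\sum_iR_i1_{(t_i,t_{i+1}]}$, with $R_i$ orthogonal and $\mathcal F_{t_i}$-measurable. Indeed, approximate it by simple matrix-valued processes and apply a Borel nearest-point map onto $\mathrm O(2m)$. By stability the costs converge. So we may assume that $R$ is simple.

On $(t_i,t_{i+1}]$, the increments of $(W,W')$ are $R_i^\top$ times those of $(B^0,B^1)$. By induction on $i$, the augmented filtration of $(B^0,B^1)$ is $\mathbb G$.

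*Step 2: an ordinary control.* Take $N$ along the sequence of Lemma 3 for $w=u-\bar u$. Define
$$
\tau_1(t)=\frac1\rho\int_0^t\chi_N,\qquad\tau_0(t)=\frac1{1-\rho}\int_0^t(1-\chi_N),\qquad W^N_t=\sqrt{1-\rho}\,B^0_{\tau_0(t)}+\sqrt\rho\,B^1_{\tau_1(t)} .
$$
Then $W^N$ is an $m$-dimensional Brownian motion. Also $\tau_i(j/N)=j/N$ and $|\tau_i(t)-t|\le1/N$. The path of $W^N$ on $[0,j/N]$ determines those of $B^0$ and $B^1$ on that interval. Its augmented filtration $\mathbb F^N$ therefore satisfies
$$
\mathcal G_{(t-1/N)^+}\subset\mathcal F^N_t. \tag{11}
$$

Let $(\mathsf T_N\phi)_t=\phi_{t-1/N}$. On $[0,1/N)$, give shifted controls a fixed value in $U$ and the shifted state the value $X_0$. By (11),
$$
u^N=(1-\chi_N)\,\mathsf T_N\bar u+\chi_N\,\mathsf T_Nu
$$
is $U$-valued and $\mathbb F^N$-progressive. Let $X^N$ and $J^N$ be its state and cost, with noise $W^N$.

The process $u^N$ agrees a.e. with a predictable $U$-valued functional of $W^N$. The same functional of $W$ belongs to $\mathcal U$ and has the same cost, because the data are deterministic. Hence $J^N\ge\inf_{\mathcal U}J$. It remains to prove $J^N\to J^{\rho,R}$.

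*Step 3: averaging.* Let $\phi^0,\phi^1\in L^2$ be $\mathbb G$-progressive. Let $\phi_N$ be $\mathbb F^N$-progressive, with $\phi_N-(1-\chi_N)\phi^0-\chi_N\phi^1\to0$ in $L^2$. We claim that, uniformly in $t$ and in probability,
$$
\begin{aligned}
\int_0^t\phi_N\,ds&\to\int_0^t\big((1-\rho)\phi^0+\rho\phi^1\big)ds,\\
\int_0^t\phi_N\,dW^N&\to\sqrt{1-\rho}\int_0^t\phi^0dB^0+\sqrt\rho\int_0^t\phi^1dB^1 .
\end{aligned}\tag{12}
$$

Approximate $\phi^i$ in $L^2$ by finite sums $\psi^i$ of terms $\xi1_{(s,s']}$, with $\xi$ bounded and $\mathcal G_{s''}$-measurable for some $s''<s$. By (11), these sums are $\mathbb F^N$-progressive for large $N$. By the Cauchy–Schwarz and Doob inequalities, it suffices to prove (12) for $\phi^i=\psi^i$ and $\phi_N=(1-\chi_N)\psi^0+\chi_N\psi^1$. For a single term,
$$
\int_0^t\chi_N\,\xi1_{(s,s']}\,dW^N=\sqrt\rho\,\xi\big(B^1_{\tau_1(t\wedge s')}-B^1_{\tau_1(t\wedge s)}\big).
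$$
This converges uniformly to the required limit, since $\tau_1(t)\to t$ uniformly. The terms with $1-\chi_N$ and the Lebesgue integrals are handled in the same way.

*Step 4: convergence.* Translations are continuous in $L^r$, so $u^N-(\bar u+\chi_Nw)\to0$ in $\mathbb L$. By Lemma 3, the processes $a^N=\mu*u^N$ and $c^N=\nu*u^N$ satisfy
$$
(1-\chi_N)(a^N-\bar a)\to0,\qquad\chi_N(a^N-a^u)\to0,\qquad c^N\to c^\rho\qquad\text{in }\mathbb L .
$$

Fix $\kappa'\in(\kappa,\frac12)$. By interpolation, uniform convergence in probability together with bounded moments of $\|\cdot\|_{\kappa'}$ implies convergence of all moments of the $\mathcal X$-distance. In particular, for the solution $X$ of (10), $\tilde X^N=\mathsf T_NX$ converges to $X$ in this sense. By (11), $\tilde X^N$ is $\mathbb F^N$-adapted.

Condition (C0) now gives, for $f=b,\sigma,\ell$ and in every $L^r$,
$$
f(t,\tilde X^N,c^N,a^N)-(1-\chi_N)f^0(X)-\chi_Nf^1(X)\to0. \tag{13}
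$$
By (10), (12) and (13), the error
$$
e^N=\tilde X^N-X_0-\int_0^\cdot b(t,\tilde X^N,c^N,a^N)\,dt-\int_0^\cdot\sigma(t,\tilde X^N,c^N,a^N)\,dW^N
$$
tends to zero uniformly in probability. By (3), $\|e^N\|_{\kappa'}$ has bounded moments. Hence $\mathbb E\|e^N\|^r\to0$ for every $r$.

Stability, applied in $\mathbb F^N$, gives $\mathbb E\|X^N-\tilde X^N\|^r\to0$. Thus $\mathbb Eh(X^N)\to\mathbb Eh(X)$, and (13) holds with $X^N$ in place of $\tilde X^N$. Since $\chi_N\to\rho$ weakly, the running costs converge too. ∎

## 5. The variational inequality

**Proposition 4.** Let $\bar u$ be optimal and $u\in\mathcal U$. Let $\Lambda,\Theta\in\mathbb L$ be $m\times m$ matrix processes, with $\Theta$ antisymmetric, and put $\gamma=\delta\sigma-\bar\sigma\Lambda$. Under (C2),
$$
\mathbb E\int_0^T\Big[\delta H+H_c\delta c+\langle q\Lambda,\delta\sigma\rangle-\tfrac12\langle q\Lambda,\bar\sigma\Lambda\rangle+\langle\bar\sigma^\top q,\Theta\rangle+\tfrac12\langle P\gamma,\gamma\rangle\Big]dt\ge0. \tag{14}
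$$
If $\gamma=0$, then (14), without its last term, holds under (C1).

**Proof.**

*Step 1: the rotation.* Put $\lambda=I+\Lambda$ and $\Theta'=\Theta+\frac12(\Lambda-\Lambda^\top)$. Take
$$
R=\exp\left[\sqrt\rho\begin{pmatrix}0&-\lambda\\ \lambda^\top&0\end{pmatrix}\right]\begin{pmatrix}e^{\rho\Theta'}&0\\0&I\end{pmatrix}.
$$
Exponentials of antisymmetric matrices are orthogonal, so their Taylor remainders are polynomially bounded. In $\mathbb L$,
$$
R=\begin{pmatrix}I-\frac\rho2\lambda\lambda^\top+\rho\Theta'&-\sqrt\rho\,\lambda\\ \sqrt\rho\,\lambda^\top&I-\frac\rho2\lambda^\top\lambda\end{pmatrix}+O(\rho^{3/2}).
$$
Equation (10), whose solution we now call $X^\rho$, becomes
$$
dX=\big[b^0+\rho(b^1-b^0)\big](X)\,dt+\big[\sigma^0+\rho g^\rho\big](X)\,dW+\sqrt\rho\,\gamma^\rho(X)\,dW'. \tag{15}
$$
Here, along any family bounded in $\mathbb S$,
$$
g^\rho=\sigma^1\lambda^\top-\tfrac12\sigma^0(I+\lambda\lambda^\top)+\sigma^0\Theta'+O(\sqrt\rho),\qquad\gamma^\rho=\sigma^1-\sigma^0\lambda+O(\rho).
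$$
Put
$$
g=\delta\sigma+\delta\sigma\Lambda^\top-\tfrac12\bar\sigma\Lambda\Lambda^\top+\bar\sigma\Theta .
$$
Let $\tilde X^\rho=\bar X+O(\rho^s)$ in $\mathbb S$, with $s\in\{\frac12,1\}$. Then (C0) gives, in $\mathbb L$ as $\rho\downarrow0$,
$$
(f^1-f^0)(\tilde X^\rho)\to\delta f,\qquad g^\rho(\tilde X^\rho)\to g,\qquad\gamma^\rho(\tilde X^\rho)=\gamma+O(\rho^s). \tag{16}
$$
The Lipschitz constants of (15) are bounded uniformly in $\rho$, because $R$ is orthogonal.

*Step 2: an exact identity.* Put $\Delta=X^\rho-\bar X$, and define the remainders
$$
e^f=f^0(X^\rho)-\bar f-f_x\Delta-\rho f_c\delta c\quad(f=b,\sigma,\ell),\qquad e^h=h(X^\rho)-h(\bar X)-h_x\Delta .
$$
The process $\Delta$ solves an equation of the form (4). So (5) gives
$$
\begin{aligned}
J^{\rho,R}-J(\bar u)={}&\rho\,\mathbb E\int_0^T\big[\ell^1-\ell^0+p\cdot(b^1-b^0)+\langle q,g^\rho\rangle+H_c\delta c\big]dt\\
&+\mathbb E\Big[e^h+\int_0^T\big(e^\ell+p\cdot e^b+\langle q,e^\sigma\rangle\big)dt\Big],
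\end{aligned}\tag{17}
$$
where $\ell^i,b^i,g^\rho$ are evaluated at $X^\rho$. The left side is nonnegative by Proposition 2.

*Step 3: the remainders under (C2).* By Taylor's formula and (16), the process $\bar X+\sqrt\rho Z^\gamma$ solves (15) up to an error $O(\rho)$ in $\mathbb S$. Stability gives $\Delta=\sqrt\rho Z^\gamma+O(\rho)$.

With $\eta=(\Delta,\rho\,\delta c)$ and $\bar y=(\bar X,\bar c)$,
$$
e^f=\int_0^1(1-s)\,D_y^2f(t,\bar y+s\eta,\bar a)(\eta,\eta)\,ds .
$$
Since $\eta/\sqrt\rho\to(Z^\gamma,0)$, the quotient $e^f/\rho$ converges in measure to $\frac12f_{xx}(Z^\gamma,Z^\gamma)$. It is bounded in every $L^r$, so it converges in every $L^r$. By (6), the second line of (17), divided by $\rho$, tends to $\frac12\mathbb E\int\langle P\gamma,\gamma\rangle\,dt$.

*Step 4: the remainders under (C1), when $\gamma=0$.* Let $Y_0=0$ and
$$
dY=(b_xY+b_c\delta c+\delta b)\,dt+(\sigma_xY+\sigma_c\delta c+g)\,dW .
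$$
Gâteaux differentiability and dominated convergence give, in every $L^r$,
$$
f^0(\bar X+\rho Y)=\bar f+\rho(f_xY+f_c\delta c)+o(\rho), \tag{18}
$$
and likewise for $h$. By (16), the $dW'$ coefficient of (15) at $\bar X+\rho Y$ is $O(\rho^{3/2})$. So $\bar X+\rho Y$ solves (15) up to an error $o(\rho)$, and stability gives $\Delta=\rho Y+o(\rho)$. By (18) and (C0), all the remainders $e^f$ are $o(\rho)$.

*Step 5: the limit.* In either case (16) applies to $X^\rho$. Divide (17) by $\rho$ and let $\rho\downarrow0$. Since
$$
\langle q,g\rangle=\langle q,\delta\sigma\rangle+\langle q\Lambda,\delta\sigma\rangle-\tfrac12\langle q\Lambda,\bar\sigma\Lambda\rangle+\langle\bar\sigma^\top q,\Theta\rangle,
$$
we obtain (14). ∎

## 6. Proofs of the main results

Take $u=\bar u$ and $\Lambda=0$ in Proposition 4, which needs only (C1). Replacing $\Theta$ by $-\Theta$ gives $\mathbb E\int\langle\bar\sigma^\top q,\Theta\rangle\,dt=0$ for all bounded antisymmetric $\Theta$. Hence $\bar\sigma^\top q$ is symmetric a.e. From now on take $\Theta=0$.

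For any symmetric $\Gamma$,
$$
\delta G=\delta\ell+p\cdot\delta b+\langle\Gamma\bar\sigma,\delta\sigma\rangle+\tfrac12\langle\Gamma\delta\sigma,\delta\sigma\rangle. \tag{19}
$$

**Proof of Theorem 1.** The matrix $A=\bar\sigma^\top P\bar\sigma-\bar\sigma^\top q$ is symmetric. Put
$$
\Psi=\delta H+H_c\delta c+\tfrac12\langle P\delta\sigma,\delta\sigma\rangle,\qquad M=K^\top\delta\sigma .
$$
The process $\Psi$ is integrable. Expanding $\langle P\gamma,\gamma\rangle$ in (14) gives
$$
\mathbb E\int_0^T\big[\Psi-\langle M,\Lambda\rangle+\tfrac12\langle A\Lambda,\Lambda\rangle\big]dt\ge0\qquad\text{for all }\Lambda\in\mathbb L. \tag{20}
$$
For $u=\bar u$ we have $\Psi=0$ and $M=0$. Hence $A\succeq0$ a.e.

For general $u$ and $\varepsilon>0$, take the bounded process $\Lambda=1_{\{|M|\le1/\varepsilon\}}(A+\varepsilon I)^{-1}M$. Then $\langle A\Lambda,\Lambda\rangle\le\langle M,\Lambda\rangle$, so (20) yields
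$$
\mathbb E\int_0^T\Psi\,dt\ge\tfrac12\,\mathbb E\int_0^T1_{\{|M|\le1/\varepsilon\}}\big\langle(A+\varepsilon I)^{-1}M,M\big\rangle\,dt .
$$
Let $\Pi=I-A^+A$ be the orthogonal projection onto $\ker A$. As $\varepsilon\downarrow0$, the integrand on the right increases to $\langle A^+M,M\rangle$ where $\Pi M=0$, and to $+\infty$ elsewhere. By monotone convergence, $\Pi M=0$ a.e. and
$$
\mathbb E\int_0^T\Psi\,dt\ge\tfrac12\,\mathbb E\int_0^T\langle A^+M,M\rangle\,dt. \tag{21}
$$

Since $K^\top\bar\sigma=A$, we have $q-\Gamma\bar\sigma=-K+KA^+A=-K\Pi$. Therefore
$$
\bar\sigma^\top(q-\Gamma\bar\sigma)=-A\Pi=0,\qquad\delta\sigma^\top(q-\Gamma\bar\sigma)=-M^\top\Pi=0 .
$$
In particular $\langle\Gamma\bar\sigma,\delta\sigma\rangle=\langle q,\delta\sigma\rangle$. So (19) becomes (7), and (21) becomes (B). ∎

**Proof of Theorem 2.** The symmetric matrix $\bar\sigma^\top q=q^\top\bar\sigma$ is unchanged by multiplication on either side by the projection $\bar\sigma^+\bar\sigma$. Hence $\Gamma$ is symmetric and $\bar\sigma^\top\Gamma\bar\sigma=\bar\sigma^\top q$.

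If $\delta\sigma=\bar\sigma\Lambda$, then $\gamma=0$ and
$$
\langle q,\delta\sigma\rangle=\langle\Gamma\bar\sigma,\delta\sigma\rangle,\qquad\langle q\Lambda,\delta\sigma\rangle-\tfrac12\langle q\Lambda,\bar\sigma\Lambda\rangle=\tfrac12\langle\Gamma\delta\sigma,\delta\sigma\rangle .
$$
By (19), inequality (14) is (B). If $\bar\sigma\bar\sigma^\top\succeq\varepsilon I$, take $\Lambda=\bar\sigma^+\delta\sigma$. ∎

**Proof of the Corollary.** Fix $v\in U$ and a progressive set $D$. Apply (B) to the control equal to $v$ on $D$ and to $\bar u$ elsewhere. Under (C1), take $D\subset\{\bar\sigma\bar\sigma^\top\succeq\varepsilon I\}$ and then let $\varepsilon\downarrow0$. This gives $G_t(v)\ge G_t(\bar u_t)$ a.e. on the set in question. Conclude with a countable dense subset of $U$ and continuity in $v$. ∎

**Pointwise form with control delay.** Suppose that (B) holds for all $u$ and that $\mu=\sum_i\mu_i\delta_{s_i}$ has finitely many atoms. Use the same test control, with $D$ inside a time interval shorter than the gaps between atoms. At each time at most one atom is affected. By Fubini's theorem, for each $v\in U$, a.e.,
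$$
\mathbb E\Big[\sum_{s_i\le T-t}\Big(G_{t+s_i}\big(\bar a_{t+s_i}+\mu_i(v-\bar u_t)\big)-G_{t+s_i}(\bar a_{t+s_i})\Big)+\int_{[0,T-t]}H_c(t+s)\,\nu(ds)\,(v-\bar u_t)\ \Big|\ \mathcal F_t\Big]\ge0 .
$$

## 7. Sharpness

### Strict improvement on Peng's principle

Let $n=m=1$, $T=3$, $X_0=0$ and $U=\mathbb R\times\{1,2\}$. Write $u=(\alpha,\beta)$, and consider
$$
dX=\alpha\,dt+\beta\,dW,\qquad J=\mathbb E\Big[\tfrac12X_3^2+\int_0^3\big(\tfrac12\alpha^2-\tfrac14\beta^2\big)dt\Big].
$$
Put $\theta_t=1/(4-t)$. Itô's formula for $\frac12\theta X^2$ gives
$$
J=\tfrac12\,\mathbb E\int_0^3\big[(\alpha+\theta X)^2+(\theta-\tfrac12)\beta^2\big]dt .
$$
The unique optimal control is $\alpha=-\theta X$, with $\beta=2$ before time $2$ and $\beta=1$ afterwards.

For any control, $p_t=\mathbb E[X_3\mid\mathcal F_t]$ and $P=1$. Both (1) and (8) require $\alpha=-p$. This is equivalent to $\alpha=-\theta X$, and then $p=\theta X$, $q=\theta\beta$ and $\Gamma=\theta$.

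Condition (8) further requires $\beta$ to minimize $(\theta-\frac12)\beta^2$. **So (8) has exactly one solution, the optimal control.**

Condition (1) requires only
$$
(\theta-\tfrac12)(v^2-\beta^2)+(1-\theta)(v-\beta)^2\ge0\qquad\text{for }v\in\{1,2\}.
$$
Both values of $\beta$ satisfy this when $3|\theta-\frac12|\le1-\theta$, that is, when $t\le12/5$. **So (1) accepts every progressive choice of $\beta$ on $[0,12/5]$**, followed by $\beta=1$.

### A converse without convexity

**Theorem 3.** Consider Markov data with no control delay. Assume that $U$ is closed and that $b,\sigma,\ell,h$ and their $x$-gradients are jointly continuous. Let $\bar u\in\mathcal U$ satisfy the following.

- The matrix $\bar\sigma$ has rank $n$ a.e., and the law of $\bar X_t$ has full support for each $t>0$.
- $|\bar u_t|\le\psi(\bar X_t)$ for some continuous function $\psi$.
- $p_t=\pi(t,\bar X_t)$, where $\pi\in C^{1,2}([0,T]\times\mathbb R^n;\mathbb R^n)$ has derivatives of polynomial growth.

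Then $\bar u$ is optimal if and only if $\bar\sigma^\top q$ is symmetric and (8) holds, with $\Gamma$ determined by $q=\Gamma\bar\sigma$.

**Proof.** Necessity was proved above. For sufficiency, compare Itô's formula for $\pi(t,\bar X_t)$ with (9). Along $\bar X$ we get $\Gamma=D\pi$ and
$$
\partial_t\pi+D\pi\,\bar b+\tfrac12\sum_{i,j}(\bar\sigma\bar\sigma^\top)_{ij}\,\partial_{ij}\pi+H_x=0. \tag{22}
$$
By the support assumption and continuity, $D\pi$ is symmetric everywhere and $\pi(T,\cdot)=Dh$. Hence $\varphi(t,x)=h(0)+\int_0^1\pi(t,sx)\cdot x\,ds$ satisfies $D\varphi=\pi$, $D\partial_t\varphi=\partial_t\pi$ and $\varphi(T,\cdot)=h$. Define
$$
F(t,x,v)=\partial_t\varphi+\ell+\pi\cdot b+\tfrac12\langle D\pi,\sigma\sigma^\top\rangle .
$$
Condition (8) says that $\bar u_t$ minimizes $F(t,\bar X_t,\cdot)$. Equation (22) says that $D_xF(t,\bar X_t,\bar u_t)=0$.

Consider the set of $(t,x)$ at which $F(t,x,\cdot)$ has a minimizer $v$ with $|v|\le\psi(x)$ and $D_xF(t,x,v)=0$. This set is closed and contains $(t,\bar X_t)$ a.e. By the support assumption it is all of $[0,T]\times\mathbb R^n$.

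Thus $F^*=\min_vF$ is locally a minimum over a fixed compact set. It is therefore continuous, and locally Lipschitz in $x$. At every point, $F^*(t,\cdot)$ is touched from above by a $C^1$ function with zero gradient. Its gradient thus vanishes wherever it exists, so $F^*$ depends only on $t$.

For every $u\in\mathcal U$, Itô's formula gives
$$
J(u)=\varphi(0,X_0)+\mathbb E\int_0^TF(t,X_t,u_t)\,dt\ge\varphi(0,X_0)+\int_0^TF^*(t)\,dt,
$$
with equality for $\bar u$. ∎

In the example, the non-optimal solutions of (1) with deterministic $\beta$ satisfy all three assumptions. So Theorem 3 is false with (1) in place of (8).

### Random coefficients

Take $dX=u\,dW$, $U=\{1,2\}$ and $J=\mathbb E[X_TW_T]=\mathbb E\int_0^T u\,dt$. If $W_T$ is regarded as a random coefficient, then $\bar u=1$, $q=1$ and $P=0$. Hence $A=-1$, and the conclusion of Theorem 1 fails. Smooth dependence on the path of $W$ is nevertheless covered by Theorem 1 once $W$ is added to the state.

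## 8. Systems with memory

### Delays through general measures

In [5] the coefficients have the form
$$
\hat f\Big(t,\int_{-d}^0X_{t+s}\,m_1(ds),\int_{-d}^0u_{t+s}\,m_2(ds)\Big),
$$
with finite measures that may differ between coefficients. Bounded deterministic initial histories can be absorbed into the time dependence. Reflect and stack the control measures, and let $\mu,\nu$ be their atomic and atomless parts. The last argument is then a block of $a+c$.

Suppose the functions $\hat f$ are deterministic and obey the bounds in (C0). If they are differentiable, (C1) holds. If they are $C^2$ with polynomially bounded second derivatives, (C2) holds. So Theorems 1 and 2 apply to this model with an arbitrary control set and with general control delay in the diffusion.

### Running maxima and reflection

**Lemma 5.** Let $\xi$ be a real Itô process with bounded drift, and with $d\langle\xi\rangle/dt$ bounded above and away from zero. Let $s<t$, and let $y$ be $\mathcal F_s$-measurable. Almost surely, $\max_{[s,t]}\xi$ differs from $y$ and is attained at exactly one point.

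**Proof.** For $t'<t$ close to $t$, put $\zeta=(\xi_{t'}-y)^2+t-t'$. Itô's isometry and the Burkholder–Davis–Gundy inequality give constants $\varepsilon,C>0$ such that
$$
\mathbb E[(\xi_t-y)^2\mid\mathcal F_{t'}]\ge\varepsilon\zeta,\qquad\mathbb E[(\xi_t-y)^4\mid\mathcal F_{t'}]\le C\zeta^2 .
$$
By Cauchy–Schwarz, $\mathbb P(\xi_t\ne y\mid\mathcal F_{t'})\ge\varepsilon^2/C$. As $t'\uparrow t$, the left side tends to $1_{\{\xi_t\ne y\}}$. So $\xi_t\ne y$ a.s.

Let $\tau=\inf\{r\ge s:\xi_r=y\}$. By Girsanov's theorem and a time change to Brownian motion, $\xi$ exceeds $y$ immediately after $\tau$ on $\{\tau<t\}$. Hence $\max_{[s,t]}\xi\ne y$ a.s.

Finally, two maximizers would force $\max_{[r,t]}\xi=\max_{[s,r]}\xi$ for some rational $r\in(s,t)$. By the first assertion this has probability zero. ∎

Now suppose that $b,\sigma$ are bounded and $\sigma\sigma^\top\succeq\varepsilon I$. Let the data satisfy (C0) and be differentiable functions of $c$ and of finitely many path functionals. Each functional may be an integral against a finite measure, or have the form
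$$
y(t)\vee\max_{s(t)\le r\le t}e\cdot x_r .
$$
Here $e\ne0$ is a fixed vector, and $s(t)<t$ and $y(t)\in[-\infty,\infty)$ are deterministic Borel functions.

The maximum functional is Gâteaux differentiable at every path with a unique maximizer, and its derivative is evaluation at that point. By Lemma 5 and Fubini's theorem, (C1) holds for every control. **Theorem 2 therefore gives the global principle (B) with running maxima in the drift, the diffusion and both costs.**

For nondegenerate noise, this covers the terminal cost $h(\sup_{[T-d,T]}X)$ excluded in [5]. It also covers normal reflection in an orthant, since the reflected coordinates are $x^i_t+0\vee\max_{[0,t]}(-x^i)$.

### Rough Volterra equations

Consider
$$
S_t=S_0+\int_0^tk_1(t-s)\,\hat b(s,S_s,u_s)\,ds+\int_0^tk_2(t-s)\,\hat\sigma(s,S_s,u_s)\,dW_s,
$$
with cost $\mathbb E[\hat h(S_T)+\int_0^T\hat\ell(t,S_t,u_t)\,dt]$. Suppose that the data satisfy the finite-dimensional versions of (C0) and (C2). Suppose also that $k_i\in C^1(0,T]$ and
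$$
|k_i(t)|+t|k_i'(t)|\le Ct^{\alpha-1/2}\qquad\text{for some }\alpha\in(0,\tfrac12].
$$

Choose $\kappa\in(\frac12-\alpha,\frac12)$, and define
$$
(\mathcal K_ix)_t=k_i(t)(x_t-x_0)-\int_0^tk_i'(t-s)(x_t-x_s)\,ds .
$$
These maps are linear, and $|(\mathcal K_ix)_t|\le C\|x^t\|_\kappa$. For an Itô process $X$ with coefficients in $\mathbb L$, integrate by parts on $[0,t-\varepsilon]$ and let $\varepsilon\downarrow0$. This gives $(\mathcal K_iX)_t=\int_0^tk_i(t-s)\,dX_s$ a.s.

Take as state $X=(X^1,X^2)=(\int\hat b\,dt,\int\hat\sigma\,dW)$. Then $S=S_0+\mathcal K_1X^1+\mathcal K_2X^2$, and the problem satisfies (C0) and (C2). By the Corollary, an optimal control minimizes, a.e.,
$$
v\mapsto\big[\hat\ell+p^1\cdot\hat b+\tfrac12\langle\Gamma^{22},\hat\sigma\hat\sigma^\top\rangle\big](t,\bar S_t,v),
$$
where superscripts denote blocks. **So the global maximum principle holds for every Hurst index $\alpha>0$**, and by (7) so does Peng's inequality. This removes the restriction $\alpha>1/3$ on the diffusion kernel in [7]. That paper allows random coefficients and somewhat more singular drift kernels, which are not treated here.
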